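\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Is every weakly amenable uniform algebra trivial?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the answer is no. There is a compact polynomially convex set $X\subset\bC^2$ such that $P(X)\neq C(X)$, although every continuous derivation from $P(X)$ to a symmetric Banach module vanishes. This algebra is normal, and every point of $X$ is a peak point. We show that one variable is not enough: for compact $K\subset\bC$, the algebra $R(K)$ is weakly amenable only if $R(K)=C(K)$. We also prove that weakly amenable uniform algebras have only trivial Jensen measures, and we give an example with a nontrivial Gleason part.
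\end{abstract}

\maketitle

\section{Introduction}

In his memoir on the cohomology of Banach algebras, Johnson called a Banach algebra amenable if all of its continuous derivations into dual bimodules are inner \cite{Joh72}. For uniform algebras this condition is very restrictive: by a theorem of Sheinberg, the only amenable uniform algebra on a compact space $X$ is the trivial one, $C(X)$ \cite{She77}. Bade, Curtis, and Dales later introduced a weaker notion \cite{BCD87}. A commutative Banach algebra is \emph{weakly amenable} if it has no non-zero continuous derivation into a symmetric Banach module. This is the analog, for Banach algebras, of being formally unramified. It is a long-standing question whether Sheinberg's theorem remains true under this weaker hypothesis; see \cite{Fei04,FH07}. To our knowledge, the question has been open even for the algebras $R(K)$ generated by the rational functions on a compact set $K\subset\bC$.

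Earlier work produced nontrivial uniform algebras with no non-zero bounded \emph{point} derivations. Wermer found one of the form $R(K)$ \cite{Wer67}, and Cole obtained others by repeatedly adjoining square roots \cite{Col68}. However, Feinstein showed that such an algebra may fail to be weakly amenable \cite{Fei04}. Heath showed that it may in addition be regular \cite{Hea05}, and Feinstein and Heath gave a regular uniform algebra that is not weakly amenable even though each of its characters is a peak point \cite{FH07}. In this paper, we answer the question in the negative.

\begin{theorem}[Theorem~\ref{thm:main} and Corollary~\ref{cor:C2}]
\label{thm:intro}
There is a compact polynomially convex set $X\subset\bC^2$ with the following properties:
\begin{enumerate}
\item $P(X)\neq C(X)$.
\item $P(X)$ is weakly amenable.
\item $P(X)$ is normal, and every point of $X$ is a peak point.
\end{enumerate}
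\end{theorem}

The number of variables is optimal, even if one allows rational functions. Indeed, we prove in Theorem~\ref{thm:planar} that $R(K)$ is weakly amenable only when $R(K)=C(K)$, which settles the planar case of the question as well. We prove in Theorem~\ref{thm:jensen} that a weakly amenable uniform algebra is natural and has only trivial Jensen measures. On the other hand, its characters need not all be peak points; see Section~\ref{sec:gleason}.

Our method shares its broad plan, killing differentials by iterated extensions, with work of Carvajal-Rojas, Datta, Olander, and St\"abler, who construct a ring of characteristic $p$ whose Frobenius is a non-surjective epimorphism \cite[\S6]{CDOS26}. Instead of extracting roots of a generator $x$, they write $x=x_1x_2x_3$, adjoin $p$-power roots of the auxiliary elements $x_1x_2$, $x_2$, $x_2x_3$, and iterate. At the level of differentials, the point is that the roots kill each term on the right of
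\[
dx=x_3\,d(x_1x_2)+x_1\,d(x_2x_3)-x_1x_3\,dx_2 .
\]
The freeness of root extensions is then used to show that $x$ has not become a $p$-th power. For algebras of complex functions, no purely algebraic version of this can work, since a reduced formally unramified $\bC$-algebra is ind-\'etale \cite{MM22}. But roots still make differentials small: if $t=u^N$ is invertible in a uniform algebra, then $t^{-1}dt=Nu^{-1}du$, while $\|u^{\pm1}\|=\|t^{\pm1}\|^{1/N}$. We therefore look for an auxiliary element $t$ such that $dz$ is a small multiple of $t^{-1}dt$. We find it in the identity
\[
dz=\frac{1}{3s}\,\frac{dt}{t},\qquad s=\sqrt{\wp(z)},\quad t=\tfrac12\wp'(z)+s^3,
\]
where $\wp$ is the Weierstrass function of a suitable hexagonal lattice. We use this identity at a sequence of shrinking scales, after removing small discs around the zeros and poles. The tower of square roots and its averaging operator, which keeps the algebra nontrivial, are due to Cole \cite{Col68}. Estimating a derivation $D$ through expressions $u^{-1}Du$ is familiar from the study of Beurling algebras \cite{BCD87}.

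Here is an outline. Section~\ref{sec:prelim} fixes terminology, and Section~\ref{sec:derivations} records some generalities on derivations. We construct the algebra in Section~\ref{sec:main} and finish the proof of Theorem~\ref{thm:intro} in Section~\ref{sec:further}. Section~\ref{sec:obstructions} contains the results on $R(K)$ and on Jensen measures, and Section~\ref{sec:gleason} gives the example with a nontrivial Gleason part.

\section{Preliminaries}
\label{sec:prelim}

Algebras are commutative, complex, and unital. A \emph{uniform algebra} on a compact Hausdorff space $X$ is a closed subalgebra $A\subset C(X)$ that separates points. We regard its elements as functions on its character space $\Phi_A\supset X$. We call $A$ \emph{natural} if $\Phi_A=X$, and \emph{normal} if, for any two disjoint closed subsets of $X$, some element of $A$ is $0$ on the first and $1$ on the second. A probability measure $\sigma$ on $\Phi_A$ is a \emph{representing measure} (resp.\ a \emph{Jensen measure}) for $x\in\Phi_A$ if
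\[
f(x)=\int f\,d\sigma\qquad\Bigl(\text{resp. }\log|f(x)|\le\int\log|f|\,d\sigma\Bigr)
\]
for all $f\in A$. It is \emph{trivial} if it is the point mass at $x$.

For compact $X\subset\bC^n$, the closure of the polynomials in $C(X)$ is denoted by $P(X)$. For compact $K\subset\bC$, we write $\Rat(K)\subset\bC(z)$ for the ring of rational functions with no poles on $K$, and $R(K)$ for its closure in $C(K)$. The algebra $R(K)$ is natural. We will use the following standard facts about a uniform algebra $A$ on $X$; see \cite{Gam69,Sto71,Dal00}.
\begin{enumerate}
\item[(F1)] Every character has a Jensen measure supported on $X$.
\item[(F2)] If $X$ is metrizable, then $x\in X$ is a peak point if and only if its only representing measure on $X$ is the trivial one.
\item[(F3)] Suppose $A$ is natural. Then $A$ is normal if and only if, for all $p\neq q$ in $X$, some element of $A$ vanishes near $q$ but not at $p$. In that case, for closed $N\subset X$, the quotient of $A$ by the ideal of functions vanishing on $N$ has character space $N$.
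\item[(F4)] If $f_1,\dots,f_n$ generate $A$ as a Banach algebra, then they map $\Phi_A$ homeomorphically onto a polynomially convex set $Y\subset\bC^n$, and this identifies $A$ with $P(Y)$.
\end{enumerate}

\begin{definition}
Let $0<\epsilon<1$. An \emph{$\epsilon$-Swiss cheese} is a set obtained from the closed unit disc by removing countably many open discs whose radii sum to at most $\epsilon$. The discs may meet each other and the unit circle.
\end{definition}

Note that the intersection of two $\epsilon/2$-Swiss cheeses is an $\epsilon$-Swiss cheese. The next lemma is classical.

\begin{lemma}
\label{lem:cheese}
If $L$ is an $\epsilon$-Swiss cheese, then $\dist(\bar z,R(L))\ge1-\epsilon$.
\end{lemma}

\begin{proof}
Let $L_n$ be the set that remains after the first $n$ discs are removed. Its area is at least $\pi(1-\epsilon^2)$, and its interior is bounded by finitely many circular arcs of total length at most $2\pi(1+\epsilon)$. A given $f\in\Rat(L)$ has no poles on $L_n$ for $n\gg0$. By Green's formula, the integral of $(\bar z-f)\,dz$ over these arcs is $2i$ times the area of $L_n$. Hence $\sup_{L_n}|\bar z-f|\ge1-\epsilon$. Now let $n\to\infty$ and use compactness.
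\end{proof}

The following examples are needed only for Theorem~\ref{thm:intro}(3) and in Section~\ref{sec:gleason}.

\begin{theorem}
\label{thm:classical}
Let $0<\epsilon<1$.
\begin{enumerate}
\item \textup{(McKissick \cite{McK63}; see also \cite[\S27]{Sto71})} There is an $\epsilon$-Swiss cheese $K$ such that $R(K)$ is normal.
\item \textup{(Wermer \cite{Wer67}; see also \cite{Fei04})} There is an $\epsilon$-Swiss cheese $K$ such that, for every $a\in K$, the functional $f\mapsto f'(a)$ on $\Rat(K)$ is unbounded for the supremum norm on $K$.
\end{enumerate}
\end{theorem}

Both properties pass to compact subsets $L\subset K$, since $\Rat(K)\subset\Rat(L)$ and restriction does not increase norms.

\section{Derivations of Banach Algebras}
\label{sec:derivations}

Let $A$ be a uniform algebra. By a \emph{derivation} of $A$, we mean a continuous linear map $D\colon A\to M$ satisfying $D(fg)=fDg+gDf$, where $M$ is a symmetric Banach $A$-module. After replacing $M$ by $1\cdot M$ and passing to an equivalent norm, we may and do assume that $M$ is unital and that $\|f\xi\|\le\|f\|\|\xi\|$ for $f\in A$ and $\xi\in M$. For $f\in A$, set
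\[
\|df\|_A\coloneqq\sup\{\|Df\| : D\text{ is a derivation of }A,\ \|D\|\le1\}.
\]
Thus $A$ is weakly amenable precisely when $\|df\|_A=0$ for all $f\in A$.

\begin{lemma}
\label{lem:basic}
Let $D$ be a derivation of $A$, and let $f\in A$.
\begin{enumerate}
\item If $h$ is holomorphic near the spectrum of $f$, then $D(h(f))=h'(f)Df$.
\item If $f$ is invertible and $D(f^2)=0$, then $Df=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Leibniz rule gives $D((\lambda-f)^{-1})=(\lambda-f)^{-2}Df$ for $\lambda$ outside the spectrum. Inserting this into the Cauchy integral for $h(f)$ yields (1). Part (2) follows from $D(f^2)=2fDf$.
\end{proof}

To bound $\|df\|_A$ from below, we will compare it with K\"ahler differentials.

\begin{lemma}
\label{lem:kahler}
Let $\cP\to A$ be a map of $\bC$-algebras with dense image, and give $\cP$ the seminorm induced from $A$. Suppose that $f\in\cP$ and $\|df\|_A<S$. Then there are finitely many $g_i,h_i\in\cP$ such that
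\[
df=\sum_i g_i\,dh_i\ \text{ in }\Omega_{\cP/\bC},\qquad \sum_i\|g_i\|^2<S,\qquad\sum_i\|h_i\|^2<S.
\]
\end{lemma}

\begin{proof}
For $\omega\in\Omega_{\cP/\bC}$, let $N(\omega)$ be the infimum of $\sum\|g_i\|\|h_i\|$ over all expressions $\omega=\sum g_i\,dh_i$. This is a seminorm with $N(g\omega)\le\|g\|N(\omega)$ and $N(dh)\le\|h\|$. So the Hausdorff completion of $\Omega_{\cP/\bC}$ is a Banach $A$-module, and $d$ induces a derivation of $A$ of norm at most $1$. Hence $N(df)<S$. Choose an expression for $df$ with $\sum\|g_i\|\|h_i\|<S$, and replace each pair $(g_i,h_i)$ by $(\lambda_i^{-1}g_i,\lambda_ih_i)$ for a suitable $\lambda_i>0$.
\end{proof}

\section{A Nontrivial Weakly Amenable Uniform Algebra}
\label{sec:main}

Let $\wp$ be the Weierstrass function with invariants $g_2=0$ and $g_3=-4$, and put $q\coloneqq\wp'/2$. Then
\begin{equation}
\label{eq:ode}
q^2=\wp^3+1,\qquad \wp'=2q,\qquad q'=3\wp^2.
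\end{equation}
In particular, the zeros of $\wp$ are simple. Let $Z\subset\bC$ be the set of zeros and poles of $\wp$, which is a union of three cosets of the period lattice. There is a constant $C_0$ such that
\begin{equation}
\label{eq:size}
\frac1{|\wp(\zeta)|}\le\frac{C_0}{\dist(\zeta,Z)},\qquad
|q(\zeta)|+|\wp(\zeta)|^{3/2}\le\frac{C_0}{\dist(\zeta,Z)^3}
\end{equation}
for all $\zeta\notin Z$. Indeed, in each case the ratio of the left side to the right side is periodic, continuous off $Z$, and bounded near each point of $Z$.

\begin{proposition}
\label{prop:estimate}
There is a constant $C_1$ with the following property. Let $A$ be a uniform algebra in which every invertible element has a square root. Let $f\in A$, and suppose that the spectrum of $f$ has distance at least $\rho>0$ from $Z$. Then
\[
\|df\|_A\le C_1\rho^{-7/8}.
\]
\end{proposition}

\begin{proof}
The elements $\wp(f)$ and $b\coloneqq q(f)$ are defined by the holomorphic functional calculus, and $\wp(f)$ is invertible. Choose $s\in A$ with $s^2=\wp(f)$, and set $t\coloneqq b+s^3$. By \eqref{eq:ode}, $t$ is invertible with inverse $b-s^3$. Taking four more square roots, we find an invertible $u\in A$ with $u^{16}=t$.

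Let $D$ be a derivation with $\|D\|\le1$. Lemma~\ref{lem:basic}(1) and \eqref{eq:ode} give $sDs=bDf$ and $Db=3s^4Df$. Therefore
\[
Dt=Db+3s^2Ds=(3s^4+3sb)Df=3st\,Df .
\]
Since $t^{-1}Dt=16u^{-1}Du$, we obtain
\[
Df=\tfrac{16}{3}\,s^{-1}u^{-1}Du,\qquad\text{and so}\qquad\|Df\|\le\tfrac{16}3\|s^{-1}\|\|u^{-1}\|\|u\|.
\]
The norm of $A$ is a supremum norm. Thus \eqref{eq:size} gives
\[
\|s^{-1}\|\le(C_0\rho^{-1})^{1/2},\qquad\|u^{\pm1}\|=\|b\pm s^3\|^{1/16}\le(C_0\rho^{-3})^{1/16}.
\]
As $\frac12+\frac3{16}+\frac3{16}=\frac78$, we may take $C_1=\frac{16}3C_0^{5/8}$.
\end{proof}

\begin{remark}
What matters is that $7/8<1$. To apply Proposition~\ref{prop:estimate} to $z/\delta$, we must remove from the unit disc about $\delta^{-2}$ discs of radius $\rho\delta$. Their radii sum to about $\rho/\delta$, and in return we get $\|dz\|_A\le C_1\delta\rho^{-7/8}$. Both quantities are small when $\rho=\delta^{9/8}$ and $\delta$ is small.
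\end{remark}

\begin{definition}
A compact set $L\subset\bC$ is \emph{perforated} if $\dist(L,2^{-8n}Z)\ge2^{-17n}$ for all $n\gg0$.
\end{definition}

Compact subsets of perforated sets are perforated. A perforated set is nowhere dense, because $\bigcup_{n\ge n_0}2^{-8n}Z$ is dense in $\bC$ for every $n_0$.

\begin{lemma}
\label{lem:perforated}
For every $0<\epsilon<1$, there is a perforated $\epsilon$-Swiss cheese.
\end{lemma}

\begin{proof}
Consider the open discs of radius $2^{-17n}$ centered at points of $2^{-8n}Z$. At most $C2^{16n}$ of them meet the closed unit disc, where $C$ is independent of $n\geq 0$. Remove these for all $n\ge n_0$. Their radii sum to at most $C\sum_{n\ge n_0}2^{-n}$, which is less than $\epsilon$ for $n_0\gg0$.
\end{proof}

We now adjoin the required roots, following Cole \cite{Col68}. We take roots of invertible elements only, so that a derivation of the resulting algebra is determined by its value on $z$.

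Let $L$ be a Swiss cheese, and set $X_0=L$ and $\cA_0=\Rat(L)$. Given a compact metrizable space $X_n$, a subalgebra $\cA_n\subset C(X_n)$, and a function $g_n\in\cA_n$ without zeros, define
\[
X_{n+1}\coloneqq\{(x,y)\in X_n\times\bC : y^2=g_n(x)\},\qquad\cA_{n+1}\coloneqq\cA_n+y_n\cA_n ,
\]
where $y_n\in C(X_{n+1})$ is the second coordinate. The map $X_{n+1}\to X_n$ is a two-sheeted covering, and we identify functions with their pullbacks. Put $X\coloneqq\varprojlim X_n$, which is compact and metrizable and surjects onto each $X_n$. Let $A_n\subset C(X_n)$ be the closure of $\cA_n$, and let $A\subset C(X)$ be the closure of $\bigcup\cA_n$.

It remains to choose the $g_n$. As soon as $\cA_n$ is defined, fix a countable dense subset of the set of its zero-free elements. By a diagonal enumeration, we arrange that every member of this subset occurs as $g_m$ for some $m\ge n$. Then every zero-free element of $A$ lies in the closure of $\{g_m : m\ge0\}$. We call such an algebra $A$ a \emph{root closure} of $R(L)$.

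\begin{lemma}
\label{lem:tower}
Let $A$ be a root closure of $R(L)$.
\begin{enumerate}
\item The algebras $A_n$ and $A$ are natural uniform algebras on $X_n$ and $X$, respectively.
\item There is a linear map $T\colon C(X)\to C(L)$ of norm $1$ whose restriction to $C(X_n)$ is the mean over the fibers of $X_n\to L$. It is the identity on $C(L)$, and $T(A)=R(L)$.
\item Every invertible element of $A$ has a square root.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) These algebras clearly separate points, and $A_0=R(L)$ is natural. If $A_n$ is natural, then a character of $A_{n+1}$ restricts to evaluation at some $x\in X_n$ and sends $y_n$ to a square root $y$ of $g_n(x)$. So it is evaluation at $(x,y)$. It follows that a character of $A$ is given by a compatible sequence of points of the $X_n$.

(2) The fiberwise means are compatible and have norm $1$, and $\bigcup C(X_n)$ is dense in $C(X)$. This defines $T$. For $a,b\in\cA_n$, the mean of $a+y_nb$ over the fibers of $X_{n+1}\to X_n$ is $a$. Hence $T(\cA_n)=\cA_0$ for all $n$, and $T(A)=R(L)$ by continuity.

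(3) If $g\in A$ is invertible, then $\|g/g_m-1\|<1$ for some $m$. Here $g_m$ is invertible in $A$ by (1). Now $g/g_m$ has a square root by the binomial series, and $g_m=y_m^2$.
\end{proof}

\begin{theorem}
\label{thm:main}
Let $L$ be a perforated $\epsilon$-Swiss cheese, and let $A\subset C(X)$ be a root closure of $R(L)$. Then $A$ is weakly amenable, and $\dist(\bar z,A)\ge1-\epsilon$. In particular, $A\neq C(X)$.
\end{theorem}

\begin{proof}
The spectrum of $z$ in $A$ is $L$. So for $n\gg0$, the spectrum of $2^{8n}z$ has distance at least $2^{-9n}$ from $Z$. By Lemma~\ref{lem:tower}(3) and Proposition~\ref{prop:estimate},
\[
\|dz\|_A\le 2^{-8n}\,C_1\,2^{63n/8}=C_12^{-n/8}.
\]
Letting $n\to\infty$, we see that every derivation $D$ of $A$ satisfies $Dz=0$. Then $D$ vanishes on $\cA_0$ by Lemma~\ref{lem:basic}(1). If $D$ vanishes on $\cA_n$, then $Dy_n=0$ by Lemma~\ref{lem:basic}(2), and so $D$ vanishes on $\cA_{n+1}$. Hence $D=0$ by continuity.

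For $f\in A$, Lemma~\ref{lem:tower}(2) and Lemma~\ref{lem:cheese} give $\|\bar z-f\|\ge\|\bar z-Tf\|\ge1-\epsilon$.
\end{proof}

\section{Some Further Properties of the Example}
\label{sec:further}

Throughout this section, $L$ is a perforated Swiss cheese and $A$ is a root closure of $R(L)$. We keep the notation of Section~\ref{sec:main}.

Let $Y$ be a compact space with a continuous map $z\colon Y\to L$. We say that $f\in C(Y)$ is \emph{locally holomorphic} if near each point of $Y$ it has the form $H\circ z$, with $H$ holomorphic on an open disc. This class is closed under sums and products, and under taking inverses and continuous square roots of zero-free functions. In particular, it contains $\cA_n$ when $Y=X_n$.

\begin{lemma}
\label{lem:range}
The range of a locally holomorphic function is nowhere dense. Consequently, the invertible elements are dense in $A$.
\end{lemma}

\begin{proof}
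The range is compact, and it is contained in a finite union of sets $H(L\cap\Delta)$ with $H$ holomorphic on a disc $\Delta$. So it suffices to show that such a set is meager. This is clear if $H$ is constant. Otherwise, apart from countably many critical points, $\Delta$ is a countable union of open sets that $H$ maps homeomorphically onto open sets. The claim follows because $L$ is nowhere dense. Thus, for $f\in\cA_n$, there are arbitrarily small $\lambda\in\bC$ such that $f-\lambda$ has no zeros, and then $f-\lambda$ is invertible in $A$.
\end{proof}

It is classical that $R(L)$ has two generators; see \cite{Ros61}. The same is true of $A$.

\begin{proposition}
\label{prop:generators}
There is $w\in A$ such that $\bC[z,w]$ is dense in $A$.
\end{proposition}

\begin{proof}
For $c\in\bC\setminus L$, $j\ge0$, and $k\ge1$, consider the open sets
\begin{align*}
U_{c,k}&\coloneqq\{w\in A:\dist((z-c)^{-1},\bC[z,w])<1/k\},\\
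V_{j,k}&\coloneqq\{w\in A:\dist(y_j,R(L)[w])<1/k\}.
\end{align*}
Let $c$ range over a countable dense subset of $\bC\setminus L$. If $w$ lies in all of these sets, then the closure of $\bC[z,w]$ contains $R(L)$ and hence every $y_j$, so it is $A$. By Baire's theorem, it is enough to show that each of these sets is dense. Fix $w_0\in\cA_n$.

We first approximate $w_0$ by elements of $U_{c,k}$. Since $\cA_n$ is a finite $\Rat(L)$-module, there is an equation $w_0^e+r_1w_0^{e-1}+\dots+r_e=0$ with $r_i\in\Rat(L)$. Put $\tau=z-c$. Choose $v\in\bC[z]$ with $v(c)\ne0$ and an integer $\ell\ge1$ such that $vr_i\tau^\ell\in\tau\bC[z]$ for all $i$. For $\eta\ne0$, set $w=w_0+\eta\tau^{-\ell}$. Multiplying the equation by $v\tau^{\ell e}$ gives
\[
v\cdot(\tau^\ell w-\eta)^e+\sum_{i=1}^e vr_i\tau^{\ell i}(\tau^\ell w-\eta)^{e-i}=0 .
\]
Hence the non-zero constant $v(c)(-\eta)^e$ lies in $\tau\bC[z,w]$. So $\tau^{-1}\in\bC[z,w]$ and $w\in U_{c,k}$. Now let $\eta\to0$.

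Next we approximate $w_0$ by elements of $V_{j,k}$. We may assume $n>j$. Let $W_n$ be the space of pairs of distinct points of $X_n$ with the same image in $L$. It is compact because $X_n\to L$ is a finite covering. There is $b_n\in\cA_n$ with $b_n(x)\ne b_n(x')$ for all $(x,x')\in W_n$: take $b_0=0$ and $b_{i+1}=b_i+\eta_iy_i$ with $\eta_i>0$ sufficiently small. The function
\[
(x,x')\longmapsto\frac{w_0(x)-w_0(x')}{b_n(x)-b_n(x')}
\]
on $W_n$ is locally holomorphic. By Lemma~\ref{lem:range}, it omits arbitrarily small values $\lambda$. For such $\lambda$, the function $w=w_0-\lambda b_n$ is injective on each fiber of $X_n\to L$.

These fibers have $2^n$ points. By interpolation, there are unique functions $c_i$ on $L$ with $y_j=\sum_{0\le i<2^n}c_iw^i$. They satisfy the linear system
\[
\sum_{0\le i<2^n}T(w^{h+i})\,c_i=T(w^hy_j),\qquad 0\le h<2^n,
\]
whose coefficients and right-hand sides lie in $R(L)$. Up to a non-zero constant, the determinant of this system is the square of a Vandermonde determinant. So it has no zeros on $L$ and is invertible in $R(L)$. Thus $c_i\in R(L)$ for all $i$, and $w\in V_{j,k}$.
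\end{proof}

The next result is a variant of well-known properties of Cole's extensions; compare \cite{Col68,Fei92}.

\begin{proposition}
\label{prop:normal}
If $R(L)$ is normal, then $A$ is normal and every point of $X$ is a peak point.
\end{proposition}

\begin{proof}
We use the criterion in (F3). Two distinct points of $X$ have distinct images in some $X_n$, so for the first assertion it suffices to show by induction that each $A_n$ is normal. Suppose $A_n$ is normal, and let $p\ne p'$ be points of $X_{n+1}$. If their images in $X_n$ differ, then a function in $A_n$ vanishes near $p'$ but not at $p$. Otherwise, they lie over the same point $x$, and $y_n(p')=-y_n(p)\ne0$. Choose a closed neighborhood $N$ of $x$ on which $|g_n-g_n(x)|<|g_n(x)|$. The holomorphic functional calculus in the quotient algebra from (F3) provides $b\in A_n$ with $b^2=g_n$ on $N$ and $b(x)=y_n(p)$. Over $N$ we have $(y_n+b)(y_n-b)=0$, and $y_n-b$ does not vanish at $p'$. So $y_n+b$ vanishes near $p'$ but not at $p$.

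Now let $\sigma$ be a representing measure for $x\in X$. If $g\in A$ is invertible, then integrating a $2^k$-th root of $g$ gives
\[
|g(x)|\le\Bigl(\int|g|^{2^{-k}}d\sigma\Bigr)^{2^k}.
\]
Letting $k\to\infty$, we get $\log|g(x)|\le\int\log|g|\,d\sigma$. By Lemma~\ref{lem:range} and Fatou's lemma, this inequality holds for all $g\in A$. Given a compact set $F\subset X\setminus\{x\}$, normality provides $g$ with $g(x)=1$ and $g|_F=0$, which forces $\sigma(F)=0$. So $\sigma$ is trivial, and $x$ is a peak point by (F2).
\end{proof}

\begin{corollary}
\label{cor:C2}
There is a compact polynomially convex set in $\bC^2$ with the three properties listed in Theorem~\ref{thm:intro}.
\end{corollary}

\begin{proof}
Let $L$ be the intersection of $1/4$-Swiss cheeses provided by Lemma~\ref{lem:perforated} and Theorem~\ref{thm:classical}(1). Then $L$ is a perforated $1/2$-Swiss cheese, and $R(L)$ is normal. A root closure of $R(L)$ is natural by Lemma~\ref{lem:tower}, and it has the three properties by Theorem~\ref{thm:main} and Proposition~\ref{prop:normal}. We conclude by Proposition~\ref{prop:generators} and (F4).
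\end{proof}

\section{Two Obstructions to Weak Amenability}
\label{sec:obstructions}

Our construction removes discs and adjoins roots. The first result of this section shows that removing discs alone can never succeed.

\begin{theorem}
\label{thm:planar}
Let $K\subset\bC$ be compact. Then $R(K)$ is weakly amenable if and only if $R(K)=C(K)$.
\end{theorem}

Let $m$ denote area measure. The proof relies on the following theorem of Calder\'on and Zygmund \cite{CZ52}; see also \cite[Chapter~20]{Mat95}. For a finite complex measure $\nu$ on $\bC$, the limit
\[
\mathcal{B}\nu(a)\coloneqq\lim_{r\to0}\int_{|z-a|>r}\frac{d\nu(z)}{(z-a)^2}
\]
exists for $m$-almost every $a$, and $m\{|\mathcal{B}\nu|>\lambda\}\le C\|\nu\|/\lambda$ for all $\lambda>0$, with $C$ an absolute constant. Integrating this distribution estimate shows that, for each set $E$ of finite area, there is a constant $C_E$ with
\begin{equation}
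\label{eq:kolmogorov}
\int_E|\mathcal{B}\nu|^{1/2}dm\le C_E\|\nu\|^{1/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
The algebra $C(K)$ is amenable \cite{Joh72}, and hence weakly amenable. Conversely, suppose $R(K)\ne C(K)$, and choose a non-zero measure $\mu$ on $K$ that annihilates $R(K)$. The Cauchy transform $\widehat\mu(a)=\int(z-a)^{-1}d\mu(z)$ converges absolutely almost everywhere, vanishes off $K$, and is not zero almost everywhere \cite[\S II.8]{Gam69}. So there is a set $E\subset K$ of positive area, containing no atom of $\mu$, on which $\widehat\mu$ converges absolutely and both $1/\widehat\mu$ and $\mathcal{B}\mu$ are defined and bounded.

For $h\in\Rat(K)$ and $a\in E$, the function
\[
z\longmapsto\frac{h(z)-h(a)-h'(a)(z-a)}{(z-a)^2}
\]
belongs to $\Rat(K)$. Integrating it against $\mu$ gives
\[
h'(a)\widehat\mu(a)=\mathcal{B}(h\mu)(a)-h(a)\mathcal{B}\mu(a).
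\]
Put $\kappa=|\mu|+m|_E$. By \eqref{eq:kolmogorov} and the Cauchy--Schwarz inequality, there is a constant $C_2$ such that
\begin{equation}
\label{eq:derivative}
\int_E|h'|^{1/2}dm\le C_2\Bigl(\int|h|\,d\kappa\Bigr)^{1/2}\qquad\text{for all }h\in\Rat(K).
\end{equation}

Now let $S>\|dz\|_{R(K)}$. By Lemma~\ref{lem:kahler} with $\cP=\Rat(K)$, we can write $1=\sum g_ih_i'$ with $\sum\|g_i\|^2<S$ and $\sum\|h_i\|^2<S$. In particular, $\sum|h_i'|^2\ge1/S$ on $K$. Apply \eqref{eq:derivative} to $h=\sum\pm h_i$ and average over all choices of signs. Using Khintchine's inequality on the left and concavity of the square root on the right, we get
\[
c\int_E\Bigl(\sum|h_i'|^2\Bigr)^{1/4}dm\le C_2\biggl(\int\Bigl(\sum|h_i|^2\Bigr)^{1/2}d\kappa\biggr)^{1/2}
\]
for an absolute constant $c>0$. Hence $c\,m(E)S^{-1/4}\le C_2\|\kappa\|^{1/2}S^{1/4}$. This bounds $S$ away from zero, so $\|dz\|_{R(K)}>0$.
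\end{proof}

\begin{remark}
In Theorem~\ref{thm:main}, the map $T\colon A\to R(L)$ is an $R(L)$-linear projection of norm one. By Theorem~\ref{thm:planar}, weak amenability therefore does not descend along such split inclusions of uniform algebras.
\end{remark}

The second obstruction rules out every uniform algebra whose Shilov boundary is smaller than its character space, no matter how many roots it contains.

\begin{theorem}
\label{thm:jensen}
Let $A$ be a uniform algebra on $X$, and let $\sigma$ be a Jensen measure for $x\in\Phi_A$. Then
\[
\int|f-f(x)|^2d\sigma\le\|df\|_A^2\qquad\text{for all }f\in A.
\]
In particular, if $A$ is weakly amenable, then all Jensen measures are trivial and $A$ is natural.
\end{theorem}

\begin{proof}
We may assume $f(x)=0$. Let $S>\|df\|_A$, and apply Lemma~\ref{lem:kahler} to the polynomial ring with one variable for each element of $A$. Only finitely many variables occur in the resulting identity. So we obtain a tuple $F=(f_1,\dots,f_n)\in A^n$ with $f_1=f$, and polynomials $g_i,h_i\in\bC[\zeta_1,\dots,\zeta_n]$, such that $d\zeta_1=\sum g_i\,dh_i$ on $\bC^n$, and such that $\sum|g_i|^2<S$ and $\sum|h_i|^2<S$ on $Y\coloneqq F(\Phi_A)$. By the Cauchy--Schwarz inequality, the Levi form of
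\[
\psi\coloneqq S\sum|h_i|^2-|\zeta_1|^2
\]
is positive semidefinite wherever $\sum|g_i|^2\le S$.

Choose $\eta>0$ and $S_0<S$ such that $\theta\coloneqq\sum|g_i|^2+\eta|\zeta|^2$ is at most $S_0$ on $Y$. Then $\theta$ is a strictly plurisubharmonic exhaustion of $\bC^n$. Let $\chi$ be a smooth, convex, non-decreasing function that vanishes on $(-\infty,S_0]$. If $\chi'$ is large enough and grows fast enough on $[S,\infty)$, then $\psi+\chi\circ\theta$ is plurisubharmonic on all of $\bC^n$. It agrees with $\psi$ on $Y$.

By Bremermann's theorem \cite{Bre56} (see also \cite{Gam78}), a continuous plurisubharmonic function on $\bC^n$ is, on each compact set, a uniform limit of finite maxima $\max_jc_j\log|G_j|$ with $c_j>0$ and $G_j$ entire. Since $G_j\circ F\in A$, the Jensen inequality yields $\psi(F(x))\le\int\psi\circ F\,d\sigma$. The left side is non-negative because $f(x)=0$. Hence
\[
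\int|f|^2d\sigma\le S\int\sum|h_i\circ F|^2d\sigma\le S^2,
\]
which proves the inequality. If $A$ is weakly amenable, it follows that every $f\in A$ equals $f(x)$ on the support of $\sigma$, so $\sigma$ is trivial. Then $x\in X$ by (F1).
\end{proof}

\section{A Weakly Amenable Uniform Algebra with a Nontrivial Gleason Part}
\label{sec:gleason}

Two characters of a uniform algebra lie in the same \emph{Gleason part} if their distance in the dual space is less than $2$. The part of a peak point is a singleton. In view of (F2), the following example shows that Theorem~\ref{thm:jensen} does not extend from Jensen measures to representing measures. We use a theorem of Gr{\o}nb{\ae}k: a closed ideal $I$ of a weakly amenable commutative Banach algebra is itself weakly amenable if $I^2$ is dense in $I$ \cite{Gro89}; see also \cite[\S2.8]{Dal00}.

\begin{proposition}
There is a separable weakly amenable uniform algebra that has two distinct characters in the same Gleason part.
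\end{proposition}

\begin{proof}
Let $L$ be the intersection of $1/4$-Swiss cheeses provided by Lemma~\ref{lem:perforated} and Theorem~\ref{thm:classical}(2), and let $A\subset C(X)$ be a root closure of $R(L)$. Since $R(L)\ne C(L)$, there are distinct points $a,a'\in L$ in the same Gleason part of $R(L)$. Indeed, some point of $L$ is not a peak point, and the part of such a point has positive area \cite[\S II.11 and \S VI.3]{Gam69}. Put
\[
v\coloneqq(z-a)(z-a'),\qquad I\coloneqq\overline{vA},\qquad B\coloneqq\bC+\bC z+I .
\]
Then $B$ is a closed subalgebra of $A$, so it is a separable uniform algebra on a quotient of $X$.

We claim that $v$ lies in the closure of $v^2R(L)$. Let $\lambda$ be a bounded functional on $R(L)$ that annihilates $v^2R(L)$. On $\Rat(L)$, it is a linear combination of the functionals sending $f$ to $f(a)$, $f'(a)$, $f(a')$, and $f'(a')$. Since $f\mapsto\lambda((z-a')^2f)$ is bounded while $f\mapsto f'(a)$ is not, the coefficient of $f'(a)$ is zero. By symmetry, so is that of $f'(a')$. Thus $\lambda(v)=0$, and the claim follows from the Hahn--Banach theorem.

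Consequently, $I^2$ is dense in $I$, and $I$ is weakly amenable by Theorem~\ref{thm:main} and Gr{\o}nb{\ae}k's theorem. So every derivation $D$ of $B$ vanishes on $I$. Then $v'Dz=Dv=0$ and $vDz=D(zv)-zDv=0$. Since the polynomials $v$ and $v'$ are coprime, $Dz=0$. Hence $B$ is weakly amenable.

Finally, each $f\in B$ is constant on the fibers of $X\to L$ over $a$ and $a'$, with values $(Tf)(a)$ and $(Tf)(a')$. This defines two distinct characters of $B$. As $\|T\|=1$, their distance in $B^*$ is at most the distance between $a$ and $a'$ in $R(L)^*$, which is less than $2$.
\end{proof}

\end{document}
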